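# The vanishing of Voisin's pseudo-volume form on Calabi–Yau varieties

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

The Kobayashi–Eisenman pseudo-volume form $\Psi_X$ of a complex $n$-fold $X$ measures how large the Jacobian of a holomorphic map from the unit polydisc $D^n$ to $X$ can be. If $X$ is projective of general type, then $\Psi_X$ is positive on a dense Zariski open set. Kobayashi conjectured that it vanishes on such a set for every other projective manifold (see [10]). This is known for surfaces ([7], [13]). In higher dimension, the central difficulty is the case of a trivial canonical bundle.

In [17], C. Voisin defined a pseudo-volume form $\Phi_X\le\Psi_X$ by allowing certain multivalued maps, the *$K$-correspondences*. She proved that $\Phi_{D^n}$ is still the Poincaré volume form, and that $\Phi_X$ is still generically positive when $X$ is of general type. She then proposed the following variant of Kobayashi's conjecture.

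CONJECTURE (Voisin). *If the projective manifold $X$ is not of general type, then $\Phi_X$ vanishes on a dense Zariski open set.*

She proved it for several classes of varieties with trivial canonical bundle, among them generic anticanonical hypersurfaces of rationally connected varieties, and for varieties fibered by these. Dedieu [4] obtained logarithmic analogues. Their proofs construct an algebraic self-correspondence which dilates the volume form, and this uses special geometry of $X$. We need no such assumption:

THEOREM 1. *If $X$ is a projective manifold with $c_1(X)=0$ in $H^2(X,\mathbb R)$, then $\Phi_X$ vanishes identically.*

The method also applies to singular models and to fibrations, and gives:

THEOREM 2. *Let $X$ be a projective manifold which is not of general type. If $X$ is uniruled or has a good minimal model, then $\Phi_X$ vanishes on a dense Zariski open set.*

Non-uniruled varieties of dimension at most three have good minimal models [11]. A variety with $\kappa\ge0$ has one as soon as the general fiber of its Iitaka fibration does [12]. Hence:

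COROLLARY 1. *Voisin's conjecture holds if $\dim X\le3$, and in any dimension $n\ge4$ if $\kappa(X)\ge n-3$. In general it follows from the good minimal model conjecture.*

We do not prove the remaining cases unconditionally, and we obtain nothing on $\Psi_X$.

The proof is analytic. Given a family of discs in $X$ with $n-1$ parameters $t$, we integrate a nowhere vanishing multiple of the holomorphic volume form along the discs, so as to write it as $dt\wedge dw$. (Such primitives along families of curves are used for two-forms in [16, Section 3].) The map $(t,w)$ then ramifies exactly where the map to $X$ does, and the problem is to make it proper over a large polydisc.

Our main tool for this is a maximum principle (Proposition 2). It is proved by attaching discs along a circle with a high power of the coordinate. This device is taken from Poletsky's theory of discs ([14], [3], [15]) and from the construction of proper discs in [6]. It is combined with integration of the last coordinate in [1], for Legendrian curves. A one-dimensional model for our problem is Heins' construction [8] of Blaschke products with prescribed critical points.

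Section 2 reduces the construction of $K$-correspondences to a property of families of discs. Section 3 contains the maximum principle, and the theorems are proved in Section 4.

We now recall the definitions of [17]. A $K$-correspondence from $D^n$ to $X$ is a reduced closed analytic subset of $D^n\times X$ of pure dimension $n$, with the following properties:

i) It is proper over $D^n$, and both projections have generic rank $n$ on each component.

ii) On a desingularization, the projections $f$ to $D^n$ and $g$ to $X$ have ramification divisors satisfying $R_f\le R_g$.

Put $dz=dz_1\wedge\dots\wedge dz_n$. Condition ii) says that $g^*\alpha/f^*dz$ is holomorphic for every local generator $\alpha$ of $K_X$. If $u\in\bigwedge^nT_{X,x}$ and $\alpha(u)=1$, one sets

$$\Phi_X(u)=\inf\ \bigl|(g^*\alpha/f^*dz)(o)\bigr|^{-1},$$

where the infimum runs over all $K$-correspondences and all points $o$ with $f(o)=0$ and $g(o)=x$.

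Throughout, $D$ is the open unit disc, $T=\overline D^{\,n-1}$, and $dt=dt_1\wedge\dots\wedge dt_{n-1}$. A map is holomorphic on a compact set if it is so in a neighbourhood. We write $|\cdot|$ for the maximum norm.

## 2. Families of discs and $K$-correspondences

In this section and the next, $Y$ is a smooth quasi-projective variety of dimension $n\ge2$, with a nowhere vanishing holomorphic $n$-form $\Omega$. The facts on Stein manifolds that we use can be found in [5].

We will need to add maps, so we first replace $Y$ by an open set of a vector space. By Jouanolou [9], there is a torsor $Z\to Y$ under a vector bundle such that $Z$ is affine. Let $Z\subset\mathbb C^N$ be defined by polynomials $Q_i$. By the Docquier–Grauert theorem, a neighbourhood of $Z$ retracts onto $Z$ by a holomorphic submersion. If the convex increasing function $\chi$ is large enough, this neighbourhood contains

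$$\mathcal N=\{\varphi<0\},\qquad \varphi(z)=\log\sum_i|Q_i(z)|^2+\chi\Bigl(\sum_j|z_j|^2\Bigr).$$

We get a holomorphic submersion $q:\mathcal N\to Y$ extending $Z\to Y$. Let $V=\mathbb C^N\times\mathbb C$, with last coordinate $\psi$ and last basis vector $\mathbf e$. Set

$$\mathcal M=\mathcal N\times\mathbb C\subset V,\qquad \Theta=e^{\psi}q^*\Omega .$$

Thus $\Theta$ is a nowhere vanishing holomorphic $n$-form on $\mathcal M$.

LEMMA 1. i) *A holomorphic map from a Stein manifold to $Y$ lifts to $Z$, and the lift can be prescribed on a closed complex submanifold.*

ii) *If $\Delta$ is a disc or $\mathbb C$, and $F:\Delta\to V$ is holomorphic, the components of $F^{-1}(\mathcal M)$ are simply connected.*

*Proof.* By Cartan's Theorem B, the pulled-back torsor has a section, and sections of a vector bundle extend from closed submanifolds. This gives i). Since $\varphi$ is plurisubharmonic on $\mathbb C^N$, the set $F^{-1}(\mathcal M)$ contains the interior of each Jordan curve that it contains. This gives ii). $\square$

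By a *family* we mean holomorphic maps

$$F:T'\times\Delta\to V,\qquad a:T'\to\Delta,$$

such that $F(t,a(t))\in\mathcal M$ for $t\in T$. Here $T'$ is a neighbourhood of $T$, and $\Delta$ is $\mathbb C$ or an open disc centered at $0$. We call $t\mapsto F(t,a(t))$ the *center* of the family. If $a$ is not mentioned, it is $0$.

Let $W_F$ be the set of $(t,y)\in T\times\Delta$ such that $y$ and $a(t)$ lie in the same component of $F(t,\cdot)^{-1}(\mathcal M)$. It is open in $T\times\Delta$. Define

$$F^*\Theta=J_F\,dt\wedge dy,\qquad w_F(t,y)=\int_{a(t)}^yJ_F(t,y')\,dy' .$$

By Lemma 1, $w_F$ is well defined on $W_F$. It is continuous, and holomorphic over the interior of $T$.

LEMMA 2. *Let $F_\nu\to F$ locally uniformly on $T'\times\Delta$, with $a$ fixed. Any compact subset of $W_F$ is contained in $W_{F_\nu}$ for large $\nu$, and $w_{F_\nu}\to w_F$ uniformly on it.*

*Proof.* The points near a given point of $W_F$ can be joined to the graph of $a$ by paths with $t$ constant, of bounded length, lying in a fixed compact subset of $W_F$. On this compact set, $F_\nu$ eventually takes values in $\mathcal M$, and $J_{F_\nu}\to J_F$ uniformly. $\square$

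Consider a pair $(\sigma,b)$, where $\sigma:T\to\mathcal M$ is holomorphic and $b\in D$. A *filling* of $(\sigma,b)$ consists of a family with center $\sigma$ and an open subset $O$ of $T\times\Delta$ containing the graph of $a$ over $T$, such that

$$\overline O\text{ is a compact subset of }W_F,\qquad |b+w_F|>1\ \text{ on }\partial O .$$

Interiors and boundaries are always taken relative to $T\times\Delta$. We say that the pair is *fillable* if it has a filling. By Lemma 2, a filling remains one, for the new pair, after a small perturbation of $F$ and $b$.

LEMMA 3. *Let $(\sigma,b)$ be fillable.*

i) *It has a filling with $\Delta=\mathbb C$ and $a=0$.*

ii) *The pair $(\sigma+\ell\mathbf e,b)$ is fillable for $\ell\in[0,\infty)+2\pi i\mathbb Z$.*

*Proof.* For i), approximate $F$ by a Taylor polynomial in $y$, and restore the center by adding a small function of $t$. This gives a filling by Lemma 2. Then translate $y$ by $a(t)$.

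For ii), adding $\ell\mathbf e$ to $F$ multiplies $w_F$ by $e^\ell$. By convexity of the disc,

$$|b|<1,\quad |b+w|>1,\quad s\ge1\quad\Longrightarrow\quad|b+sw|>1. \tag{2.1}$$

Hence the result. $\square$

PROPOSITION 1. *Assume that $(\sigma,0)$ is fillable, and write $\sigma(0)=(z_0,\psi_0)$. There is a $K$-correspondence from $D^n$ to $Y$, with a point $o$ over $(0,q(z_0))$, such that*

$$(g^*\Omega/f^*dz)(o)=e^{-\psi_0}.$$

*It induces a $K$-correspondence to $X$, with the same Jacobian at $o$, for any étale map $Y\to X$.*

*Proof.* Take a filling $(F,O)$ with $a=0$. Adding to $F$ a small general linear map in $(t,y)$ does not change $F(0,0)$, and allows us to assume $J_F(0,0)\ne0$. Let $\Sigma$ be the component of $o=(0,0)$ in

$$\{(t,y)\in O:\ t\in D^{n-1},\ |w_F(t,y)|<1\}.$$

Since $|w_F|>1$ on $\partial O$, the map $f=(t,w_F):\Sigma\to D^n$ is proper. Write $F=(F',\psi)$ and $g=q\circ F'$. Then

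$$f^*dz=J_F\,dt\wedge dy=e^{\psi}g^*\Omega . \tag{2.2}$$

In particular, $f$ and $g$ are local isomorphisms at $o$.

By Remmert's theorem, the image of $(f,g)$ is an irreducible closed analytic subset of $D^n\times Y$, proper over $D^n$. The ratio of the pull-backs of $\Omega$ and $dz$ is a meromorphic function on it, which is locally bounded by (2.2) and properness. It is therefore holomorphic on a desingularization, and it takes the value $e^{-\psi_0}$ at a point over the branch defined by $(\Sigma,o)$. The same argument applies to the image in $D^n\times X$, using local generators of $K_X$. $\square$

## 3. A maximum principle for fillable pairs

This section is occupied by the proof of the following statement.

PROPOSITION 2. *Let $\Gamma:T\times\overline D\to\mathcal M$, $\beta:\overline D\to D$ and $a:T\to D$ be holomorphic. Assume that*

$$\Gamma^*\Theta=dt\wedge d\beta ,$$

*and that $\beta\circ a$ is a constant $b$. Put $\sigma(t)=\Gamma(t,a(t))$. If $(\Gamma(\cdot,\xi),\beta(\xi))$ is fillable for every $\xi\in\partial D$, then $(\sigma,b)$ is fillable.*

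Let us outline the argument. Finitely many fillings serve on arcs covering the circle, and we attach them to $\Gamma$ by the substitution $y=\zeta^M$, with $M$ large. The difficulty is to pass from one filling to the next. Near an endpoint of an arc, we contract the parameter $t$, so that the zeros of $w$ hardly move with it. We can then cut along a curve avoiding these zeros, and make $w$ large on the cut by increasing $\psi$. As this is done on arbitrarily short arcs, the effect on the center tends to zero.

We begin with the boundary data. Let $\mathbf 1_1,\dots,\mathbf 1_L$ be the standard basis of $\mathbb R^L$.

LEMMA 4. *There exist*

- *a subdivision of $\partial D$ into closed arcs $I_1,\dots,I_L$, $L\ge2$, with set of endpoints $\Xi$;*
- *holomorphic maps $H_0,\dots,H_L:T'\times\mathbb C\to V$ vanishing for $y=0$, and open sets $O_1,\dots,O_L\subset T\times\mathbb C$;*
- *an integer $k\ge2$ and constants $0<\rho<1$, $A>0$, $B>0$;*

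*with the following properties. For $\xi\in\partial D$ and $\kappa\in[0,1]^L$, put*

$$G_{\xi,\kappa}(t,y)=\Gamma(t,\xi)+H_0(t,y)+\sum_{j=1}^LH_j(t,\kappa_jy^k),$$

*and let $W_{\xi,\kappa}$, $w_{\xi,\kappa}$ be the corresponding set and primitive. Then:*

a) *For $\xi\in I_j$, $(G_{\xi,\mathbf 1_j},O_j)$ is a filling of $(\Gamma(\cdot,\xi),\beta(\xi))$.*

b) *The set $T\times\{|y|\le\rho\}$ is contained in every $O_j$ and in every $W_{\xi,\kappa}$.*

c) *Let $\xi\in\Xi$ and $|t|\le e^{-A}$. The inequality $e^B|w_{\xi,\kappa}(t,y)|>2$ holds if $|y|=\rho$. It also holds if $\xi\in I_j$, $\kappa=\mathbf 1_j$, $(t,y)\in\overline{O_j}$ and $y\in[\rho,\infty)$.*

*Proof.* By Lemmas 2 and 3 and compactness of the circle, we can choose $I_j,H_j,O_j$, for $j\ge1$, so that $(\Gamma(\cdot,\xi)+H_j,O_j)$ is a filling for all $\xi\in I_j$.

We next look for $H_0=y(v_0+\sum t_iv_i)$, with $v_i\in V$, such that for each $\xi\in\Xi$ the germ at $y=0$ of

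$$J_{\Gamma(\cdot,\xi)+H_0}(0,y)\tag{3.1}$$

is nonzero. Choose $v_0$ whose contraction with $\Theta$ is nonzero at the points $\Gamma(0,\xi)$, $\xi\in\Xi$. For a fixed small $y\ne0$, (3.1) is then a nonzero polynomial in $v_1,\dots,v_{n-1}$, so a general choice of these works.

Choose $k\ge2$ such that $k-1$ exceeds the vanishing orders of the germs (3.1). Adding terms divisible by $y^k$ to the family changes (3.1) by $O(y^{k-1})$. Thus for $\xi\in\Xi$, the germ $w_{\xi,\kappa}(0,\cdot)$ has a nonzero leading term which is independent of $\kappa$.

The pull-back of a filling by $y\mapsto y^k$ is a filling. Replace each $O_j$ by its inverse image, and multiply $H_0$ by a small positive constant. This preserves the vanishing orders in (3.1), and a) follows from Lemma 2. For small $\rho$, b) holds, and $w_{\xi,\kappa}(0,y)\ne0$ for $\xi\in\Xi$, $|y|=\rho$ and all $\kappa$.

For $\xi\in\Xi\cap I_j$, the function $w_{\xi,\mathbf 1_j}(0,\cdot)$ has finitely many zeros in the fiber of $\overline{O_j}$ over $t=0$. After a rotation of $y$, none of these zeros is real and positive. By compactness, $|w_{\xi,\kappa}|$ then has a positive lower bound on the sets considered in c), provided $A$ is large. It remains to take $B$ large. $\square$

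We now construct a sequence of families $(F_\nu,a)$ with center $\sigma$, for $\nu\to\infty$. The data of Lemma 4 are fixed once and for all. The objects $\lambda$, $\kappa_j$, $M$, $I'_j$ below depend on $\nu$, which we omit from the notation.

First choose $\lambda$, holomorphic on $\overline D$, such that $\operatorname{Re}\lambda>0$ and

$$\begin{aligned}
&\operatorname{dist}(\lambda(\zeta),[0,1])<1/\nu &&\text{on }\overline D,\\
&|\lambda(\zeta)|<1/\nu &&\text{if }\operatorname{dist}(\zeta,\Xi)\ge1/\nu,\\
&|\lambda(\xi)-1|<1/\nu &&\text{for }\xi\in\Xi .
\end{aligned}\tag{3.2}$$

For example, take $\lambda=1-\prod_{\xi\in\Xi}\bigl((1-r\bar\xi\zeta)/2\bigr)^{\epsilon}$, with $\epsilon>0$ small and then $r<1$ close to $1$. Let $\Delta_\nu\supset\overline D$ be an open disc centered at $0$ on which $\Gamma$ and $\lambda$ are defined and $\operatorname{Re}\lambda>0$.

Around each $\xi\in\Xi$, choose an arc centered at $\xi$, of length less than $1/\nu$, on which $|\lambda-1|<1/\nu$. For each $j$, choose a continuous function $\partial D\to[0,1]$ which agrees with the characteristic function of $I_j$ outside the middle thirds of these arcs. Approximate it within $1/\nu$ by a Laurent polynomial $\kappa_j(\zeta)$.

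Next choose $M\ge\nu^2$ so large that the following hold:

- Each $\kappa_j(\zeta)\zeta^M$ is a polynomial of degree at most $2M$.
- For $\xi\in\partial D$ and $v\in\mathbb C$ with $|v|\le\nu$, the point $\xi e^{v/M}$ lies in $\Delta_\nu$. The values of $\lambda$ and the $\kappa_j$ there are within $1/\nu$ of their values at $\xi$.
- Each outer third of the arcs just chosen contains an $M$-th root of unity.

Pick one such root in each outer third. These roots cut the circle into $L$ closed *short arcs*, around the points of $\Xi$, and $L$ closed arcs $I'_j\subset I_j$. We have

$$|\lambda-1|<1/\nu\ \text{ on the short arcs},\qquad |\kappa-\mathbf 1_j|\le1/\nu\ \text{ on }I'_j. \tag{3.3}$$

The maximum principle and Bernstein's inequality, applied to $\kappa_j\zeta^M$, give on $\overline D$

$$|\kappa_j\zeta^{kM}|\le2|\zeta|^M,\qquad |(\kappa_j\zeta^{kM})'|\le(2k+2)M|\zeta|^{M-1}. \tag{3.4}$$

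Define

$$\begin{aligned}
P_\nu(t,\zeta)&=\Gamma(t,\zeta)+H_0(t,\zeta^M)+\sum_{j=1}^LH_j\bigl(t,\kappa_j(\zeta)\zeta^{kM}\bigr)+E_\nu(t),\\
F_\nu(t,\zeta)&=P_\nu\bigl(e^{-A\lambda(\zeta)}t,\zeta\bigr)+\bigl(B+(n-1)A\bigr)\lambda(\zeta)\,\mathbf e .
\end{aligned}$$

The term $E_\nu$ serves to correct the center, and is chosen as follows. Let $\sigma_\nu$ be the center obtained with $E_\nu=0$. On a fixed neighbourhood of $T$, the map $a$ takes values in a compact subset of $D$. There, by (3.2) and (3.4), $\sigma_\nu$ tends uniformly to $\sigma$, and $\iota_\nu(t)=e^{-A\lambda(a(t))}t$ tends uniformly to the identity. So $\iota_\nu^{-1}$ is defined on a fixed smaller neighbourhood of $T$ for large $\nu$. We take $E_\nu=(\sigma-\sigma_\nu)\circ\iota_\nu^{-1}$. Then $(F_\nu,a)$ has center exactly $\sigma$, and $E_\nu\to0$ uniformly near $T$.

Since $\Theta=e^\psi q^*\Omega$, we have

$$J_{F_\nu}(t,\zeta)=e^{B\lambda(\zeta)}\,J_{P_\nu}\bigl(e^{-A\lambda(\zeta)}t,\zeta\bigr). \tag{3.5}$$

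Note that no derivative of $\lambda$ occurs in this formula.

Finally, let $U_\nu\subset T\times\Delta_\nu$ be the union of $\{|\zeta^M|<\rho\}$ and of the sets

$$\bigl\{(t,\zeta):\ \zeta\ne0,\ \ \zeta/|\zeta|\in\operatorname{int}I'_j,\ \ (e^{-A\lambda(\zeta)}t,\zeta^M)\in O_j\bigr\},\qquad 1\le j\le L .$$

It is open, and $|\zeta^M|$ is bounded on it independently of $\nu$. For large $\nu$, it is therefore relatively compact in $T\times\Delta_\nu$, and it contains the graph of $a$.

LEMMA 5. *Let $(t_\nu,\zeta_\nu)\in\overline{U_\nu}$, for a sequence of indices tending to infinity. Assume that $t_\nu$, $\zeta_\nu$, $\zeta_\nu^M$ converge to $t$, $\xi$, $y$. If $y\ne0$, assume also that $\lambda(\zeta_\nu)\to\ell$ and $\kappa(\zeta_\nu)\to\kappa$. Then $(t_\nu,\zeta_\nu)\in W_{F_\nu}$ for large $\nu$. If $y\ne0$, then*

$$b+w_{F_\nu}(t_\nu,\zeta_\nu)\longrightarrow\beta(\xi)+e^{B\ell}\,w_{\xi,\kappa}(e^{-A\ell}t,y). \tag{3.6}$$

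*Proof.* We first consider the region $T\times\{|\zeta^M|\le\eta\}$, for small $\eta>0$. By (3.4), $P_\nu=\Gamma+O(\eta)+o(1)$ there. Thus $P_\nu$ takes values in a fixed compact subset of $\mathcal M$, and the region is contained in $W_{F_\nu}$ for large $\nu$. Again by (3.4),

$$\partial_tP_\nu=\partial_t\Gamma+O(|\zeta|^M)+o(1),\qquad \partial_\zeta P_\nu=\partial_\zeta\Gamma+O(M|\zeta|^{M-1}),$$

with constants independent of $\nu$ and $\eta$. Hence

$$J_{P_\nu}=\beta'(\zeta)+O(M|\zeta|^{M-1})+o(1).$$

By (3.2), $e^{B\lambda}$ is uniformly bounded, and equals $1+o(1)$ outside the $1/\nu$-neighbourhood of $\Xi$. We integrate (3.5) along the segments from $a(t)$ to $0$ and from $0$ to $\zeta$. Since $\beta\circ a=b$, we get, uniformly on the region,

$$b+w_{F_\nu}(t,\zeta)=\beta(\zeta)+O(\eta)+o(1). \tag{3.7}$$

The case $y=0$ is now settled.

Suppose $y\ne0$. Then $\xi\in\partial D$, $\ell\in[0,1]$ and $\kappa\in[0,1]^L$. Put $t^*=e^{-A\ell}t$. By the definition of $U_\nu$ and (3.3), either $|y|\le\rho$, or for some $j$ we have $\xi\in I_j$, $\kappa=\mathbf 1_j$ and $(t^*,y)\in\overline{O_j}$. In both cases $(t^*,y)\in W_{\xi,\kappa}$.

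In the fiber of $W_{\xi,\kappa}$ over $t^*$, join $y$ to a point $y'$ of modulus $\eta/2$ by a path avoiding $0$. Write this path as $ye^{v}$, where $v$ describes a path in $\mathbb C$ starting at $0$. By the choice of $M$, we have, locally uniformly in the first variable and in $v$,

$$P_\nu(\cdot,\zeta_\nu e^{v/M})\longrightarrow G_{\xi,\kappa}(\cdot,ye^v),\qquad\lambda(\zeta_\nu e^{v/M})\longrightarrow\ell .$$

So for large $\nu$, the path $\zeta_\nu e^{v/M}$ is mapped into $\mathcal M$ by $F_\nu(t_\nu,\cdot)$, and it ends in the region considered above. This shows that $(t_\nu,\zeta_\nu)\in W_{F_\nu}$.

By (3.5) and the change of variable from $\zeta$ to $v$, the integral of $J_{F_\nu}\,d\zeta$ along this path tends to

$$e^{B\ell}\bigl(w_{\xi,\kappa}(t^*,y')-w_{\xi,\kappa}(t^*,y)\bigr).$$

Now apply (3.7) at the end of the path. Since $w_{\xi,\kappa}(t^*,y')=O(\eta)$ and $\eta$ is arbitrarily small, (3.6) follows. $\square$

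*Proof of Proposition 2.* We claim that $(F_\nu,a,U_\nu)$ is a filling of $(\sigma,b)$ for large $\nu$. Any sequence of points of the $\overline{U_\nu}$ has a subsequence to which Lemma 5 applies. Hence $\overline{U_\nu}\subset W_{F_\nu}$ for large $\nu$. It remains to show that, for points of $\partial U_\nu$, the limit (3.6) has modulus greater than $1$.

A point $(t,\zeta)\in\partial U_\nu$ satisfies $|\zeta^M|\ge\rho$. By Lemma 4 b), it is of one of the following types:

1. $\zeta/|\zeta|\in I'_j$ and $(e^{-A\lambda(\zeta)}t,\zeta^M)\in\partial O_j$.
2. $\zeta/|\zeta|$ is an endpoint of $I'_j$ and $(e^{-A\lambda(\zeta)}t,\zeta^M)\in\overline{O_j}$. Here $\zeta^M\in[\rho,\infty)$, since the endpoints are $M$-th roots of unity.
3. $\zeta/|\zeta|$ lies in a short arc and $|\zeta^M|=\rho$.

We may assume that the type and the index $j$ are constant along the sequence.

In the first case, $\xi\in I_j$, $\kappa=\mathbf 1_j$ and $(e^{-A\ell}t,y)\in\partial O_j$. We conclude by Lemma 4 a) and (2.1).

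In the other two cases, $\xi\in\Xi$, and $\ell=1$ by (3.3); moreover $\kappa=\mathbf 1_j$ in the second case. By Lemma 4 c), the limit has modulus greater than $2-|\beta(\xi)|>1$. $\square$

## 4. The vanishing of $\Phi_X$

Theorems 1 and 2 will be deduced from the following statement.

THEOREM 3. *Let $Y$ be a smooth quasi-projective $n$-fold with a nowhere vanishing holomorphic $n$-form $\Omega$. Let $p:Y\to S$ be a smooth morphism of relative dimension $d\ge1$, and let $Y_0$ be the fiber through a point $x_0$. Assume that every point of $Y_0$ near $x_0$ lies, together with $x_0$, on an irreducible complete curve in $Y_0$. Then for any étale map $Y\to X$, the form $\Phi_X$ vanishes at the image of $x_0$.*

If $d=1$, the component of $Y_0$ through $x_0$ is an elliptic curve, and $p$ is proper on a suitable analytic neighbourhood of it. The flow of a nowhere vanishing vertical vector field gives an étale holomorphic map $D^{n-1}\times\mathbb C\to Y$ through $x_0$. So even $\Psi_X$ vanishes at that point. We assume from now on that $d\ge2$.

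We will measure how large $\operatorname{Re}\psi$ must be for certain pairs near $x_0$ to be fillable. A local construction shows that this threshold, if it is not zero, is strictly smaller on a small polydisc than on a larger one (Proposition 3). The complete curves give the opposite inequality (Proposition 4).

Choose local coordinates $(s,x)\in\mathbb C^{n-d}\times\mathbb C^d$ centered at $x_0$, with $p=s$. Replacing $x_d$ by a suitable primitive, we may assume

$$\Omega=ds_1\wedge\dots\wedge ds_{n-d}\wedge dx_1\wedge\dots\wedge dx_d .$$

Fix $r>0$ such that the chart contains $\{|s|<5r,\ |x|<5r\}$, and the assumption on curves holds for all $(0,x)$ with $|x|\le3r$.

LEMMA 6. *There is $0<\delta<r$ with the following property. For every $x$ with $|x|\le3r$, there exist an open Riemann surface $C'$, a domain $C\Subset C'$, a point $c_0\in C$ and a holomorphic map*

$$\gamma:\{|s|<2\delta\}\times C'\to Y$$

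*such that*

$$p(\gamma(s,c))=s,\qquad\gamma(s,c_0)=(s,x),$$

*and such that for $c\in\partial C$, we have $\gamma(s,c)=(s,x(s,c))$ with $|x(s,c)|<r$.*

*Proof.* By compactness, it is enough to treat all $x$ near a given point $x^*$. If $|x^*|<r$, take $\gamma$ independent of $c$.

Otherwise, let $\pi:\widehat C\to Y_0$ be the normalization of a complete curve, with $\pi(c_0)=(0,x^*)$ and $\pi(c_1)=x_0$. Let $C\Subset C'$ be the complements of two closed discs around $c_1$, both mapped into $\{|x|<r/2\}$.

On the Stein curve $\widehat C\setminus\{c_1\}$, lift $\pi$ to a map $\tilde\pi$ to $Z$. Vector bundles on this curve are trivial, and their exact sequences split. So there are linear maps $\Lambda(c):\mathbb C^{n-d}\times\mathbb C^d\to\mathbb C^N$, holomorphic in $c$, such that $dq\circ\Lambda(c)$ is an isomorphism and $dp\circ dq\circ\Lambda(c)$ is the first projection. Consider

$$q\bigl(\tilde\pi(c)+\Lambda(c)(v',v'')\bigr).$$

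By the implicit function theorem, applied uniformly on $\overline{C'}$, we can replace the variable $v'$ by the value $s$ of $p$ at this point. We obtain a map $\gamma_1(s,v'',c)$, defined for small $(s,v'')$, with $p\circ\gamma_1=s$ and $\gamma_1(0,0,c)=\pi(c)$.

For $c=c_0$ this map is a local isomorphism. So we can solve $\gamma_1(s,v'',c_0)=(s,x)$ for $v''=v''(s,x)$, when $(s,x)$ is near $(0,x^*)$. Then $\gamma(s,c)=\gamma_1(s,v''(s,x),c)$ has the required properties, by continuity. $\square$

Fix such a $\delta$. From now on we write $t=(s,\tau)$, with $s\in\overline D^{\,n-d}$ and $\tau\in\overline D^{\,d-1}$. We consider triples $(\sigma,\psi,b)$, where $\sigma:T\to Z$ is holomorphic, and $\psi\in\mathbb C$ and $b\in D$ are constants. The triple is called fillable if the pair $((\sigma,\psi),b)$ is. Its *weight* is

$$\frac{|e^\psi|}{1-|b|^2}.$$

For $\rho=r$ or $3r$, let $m(\rho)\in[0,\infty]$ be the infimum of the $u>0$ with the following property: every triple of weight greater than $u$ is fillable, whenever $\sigma$ lifts a map

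$$t\mapsto(\delta s,x),\qquad x\text{ constant},\quad|x|\le\rho .$$

Clearly $m(r)\le m(3r)$. We first extend this property to some nonconstant $x$.

LEMMA 7. *Let $\sigma$ lift $t\mapsto(\delta s,x(t))$, where $|x(t)|<\rho$ on $T$. Assume either that $x_d$ is constant, or that $x$ depends only on $s$. Then every triple $(\sigma,\psi,b)$ of weight greater than $m(\rho)$ is fillable.*

*Proof.* We allow constant coordinates to have modulus $\rho$, and argue by induction on the number of nonconstant coordinates. If there is none, this is the definition of $m(\rho)$.

Suppose $x_i$ is not constant. Put

$$\gamma(t,\xi)=\bigl(\delta s,\ x_1(t),\dots,x_{i-1}(t),\ \rho\xi,\ x_{i+1}(t),\dots,x_d(t)\bigr),\qquad a(t)=x_i(t)/\rho .$$

As $d\ge2$, under either assumption some $x_j$ with $j\ne i$ depends only on $s$. Thus $\gamma^*\Omega=0$.

By Lemma 1, $\gamma$ has a lift $\tilde\gamma$ to $Z$ which equals $\sigma$ along the graph of $a$. For $|\xi|=1$, the triple $(\tilde\gamma(\cdot,\xi),\psi,b)$ is fillable by induction. We conclude by Proposition 2, applied with $\Gamma=(\tilde\gamma,\psi)$ and $\beta\equiv b$. $\square$

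PROPOSITION 3. *The number $m(3r)$ is finite. If it is nonzero, then $m(r)<m(3r)$.*

*Proof.* Let $\sigma$ lift $t\mapsto(\delta s,x)$, with $|x|\le3r$, and let $(\sigma,\psi,b)$ have weight $u$. Consider

$$\gamma(t,\xi)=\bigl(\delta s,\ x_1+r\xi\tau_1,\dots,x_{d-1}+r\xi\tau_{d-1},\ x_d+r\xi\bigr).$$

With $h=\delta^{n-d}r^d/d$, we have $\gamma^*\Omega=dt\wedge d(h\xi^d)$. Choose a lift $\tilde\gamma$ equal to $\sigma$ for $\xi=0$. Introduce the Möbius map

$$\mu(w)=\frac{b+\alpha w}{1+\bar b\alpha w},\qquad\alpha=\frac{e^\psi}{1-|b|^2},$$

so that $\mu(0)=b$, $\mu'(0)=e^\psi$ and $|\alpha|=u$. Put

$$\beta(\xi)=\mu(h\xi^d),\qquad\Gamma=\bigl(\tilde\gamma,\ \log\mu'(h\xi^d)\bigr),$$

where the logarithm takes the value $\psi$ at $\xi=0$. These maps are defined for $|\xi|\le1$ and $|b|uh|\xi|^d<1$, and they satisfy $\Gamma^*\Theta=dt\wedge d\beta$.

Suppose $uh>1$. Choose $0<\theta<1$ with $uh\theta^d>1$ and $|b|uh\theta^d<1$. Then $|\beta|>1$ on $|\xi|=\theta$. So $\Gamma$ and the set $T\times\{|\xi|<\theta\}$ form a filling. This shows that $m(3r)\le1/h$.

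Suppose now that $uh<1$ and $|x|\le r$. Then $\beta(\overline D)\subset D$. The triples obtained for $|\xi|=1$ have weight

$$\frac{|\mu'(h\xi^d)|}{1-|\mu(h\xi^d)|^2}=\frac{u}{1-u^2h^2}.$$

They satisfy the assumptions of Lemma 7 with $\rho=3r$, their last coordinate being constant. By Proposition 2 with $a=0$, the triple $(\sigma,\psi,b)$ is therefore fillable as soon as

$$\frac{u}{1-u^2h^2}>m(3r).$$

If $0<m(3r)\le1/h$, this inequality holds for some $u<m(3r)$. Lemma 3 ii) then gives $m(r)\le u<m(3r)$. $\square$

PROPOSITION 4. *We have $m(3r)\le m(r)$.*

*Proof.* Fix $b\in D$, a point $x$ with $|x|\le3r$, and a lift $\sigma$ of $t\mapsto(\delta s,x)$. Take $\gamma$ as in Lemma 6. Lift $(t,c)\mapsto\gamma(\delta s,c)$ to a holomorphic map $(t,c)\mapsto\sigma_c(t)\in Z$, with $\sigma_{c_0}=\sigma$. For $c\in C'$, define

$$v(c)=\inf\{\ell\in\mathbb R:\ (\sigma_c,\psi,b)\text{ is fillable for all }\psi\text{ with }\operatorname{Re}\psi=\ell\}.$$

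By Lemma 3, $(\sigma_c,\psi,b)$ is fillable whenever $\operatorname{Re}\psi>v(c)$. We show that $v$ is subharmonic, the constant $-\infty$ being allowed.

First, $v(c)<\infty$. Choose a holomorphic frame $\varepsilon_1(s),\dots,\varepsilon_d(s)$ of $\ker dp$ along $s\mapsto\gamma(\delta s,c)$. Lift it through $dq$ at $\sigma_c(t)$ to holomorphic maps $\tilde\varepsilon_i:T\to\mathbb C^N$. Let

$$F(t,y)=\Bigl(\sigma_c(t)+y\bigl(\tilde\varepsilon_d(t)+\textstyle\sum_{i<d}\tau_i\tilde\varepsilon_i(t)\bigr),\ \psi\Bigr).$$

Since $q\circ\sigma_c$ does not depend on $\tau$, we find

$$J_F=e^\psi y^{d-1}\bigl(j(t)+O(y)\bigr),$$

with $j$ nowhere zero on $T$. Hence $e^{-\psi}w_F$, which is independent of $\psi$, has no zero on $T\times\{|y|=\eta\}$ for small $\eta>0$. So $F$ and $T\times\{|y|<\eta\}$ form a filling when $\operatorname{Re}\psi$ is large.

Next, $v$ is upper semicontinuous. Indeed, a filling for $(c,\psi)$ gives one for all nearby $(c',\psi')$, by adding the difference of the centers and using Lemma 2. Moreover the line $\operatorname{Re}\psi=\ell$ is compact modulo $2\pi i\mathbb Z$.

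Finally, identify a closed coordinate disc of $C'$ with $\overline D$. Let $Q$ be a polynomial with $\operatorname{Re}Q>v$ on $\partial D$, and put $\Gamma(t,\xi)=(\sigma_\xi(t),Q(\xi))$. The map $q\circ\sigma_\xi$ is independent of $\tau$, and $d\ge2$, so $\Gamma^*\Theta=0$. Proposition 2, with $\beta\equiv b$ and $a=0$, shows that $(\sigma_0,Q(0),b)$ is fillable. The same holds after adding an imaginary constant to $Q$. Thus $v(0)\le\operatorname{Re}Q(0)$, which proves the submean value inequality.

For $c\in\partial C$, Lemmas 6 and 7 give $e^{v(c)}\le m(r)(1-|b|^2)$. By the maximum principle, the same bound holds at $c_0$. As $b$, $x$ and $\sigma$ were arbitrary, this proves the proposition. $\square$

*Proof of Theorem 3.* Propositions 3 and 4 force $m(3r)=0$. Let $\sigma$ be a lift of $t\mapsto(\delta s,0)$. Then $(\sigma,\psi,0)$ is fillable for every $\psi$. We apply Proposition 1 and let $\operatorname{Re}\psi$ tend to $-\infty$. $\square$

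*Proof of Theorem 1.* Some finite étale cover $Y$ of $X$ has trivial canonical bundle [2]. Any two points of the connected projective manifold $Y$ lie on an irreducible curve. So Theorem 3 applies at every point of $Y$, with $S$ a point. $\square$

*Proof of Theorem 2.* If $X$ is uniruled, there is a dominant morphism $S\times\mathbb P^1\to X$, with $S$ smooth of dimension $n-1$. Then $\Psi_X$, hence $\Phi_X$, vanishes on the image of its étale locus.

Now let $X'$ be a good minimal model of $X$. We use the following properties. The variety $X'$ is normal and projective. It has an open subset $X''$, with complement of codimension at least two, which is isomorphic to an open subset of $X$. Finally, a positive multiple of $K_{X'}$ is the pull-back of a line bundle under a surjective morphism $p:X'\to S'$, where $\dim S'=\kappa(X)<n$.

Let $S\subset S'$ be a smooth dense open set on which this line bundle is trivial, and put $X^\circ=X''\cap p^{-1}(S)$. The canonical bundle of $X^\circ$ is torsion. So there is a connected finite étale cover $Y\to X^\circ$ with trivial canonical bundle.

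Let $\overline Y$ be the normalization of $p^{-1}(S)$ in the function field of $Y$. It is projective over $S$, and $\overline Y\setminus Y$ has codimension at least two. After shrinking $S$, we may assume that $Y\to S$ is smooth, that the fibers $\overline Y_s$ are normal of pure dimension $d=n-\kappa(X)$, and that $\overline Y_s\setminus Y_s$ has codimension at least two in $\overline Y_s$.

Take two points of $Y_s$ in the same component of $\overline Y_s$. By Bertini's theorem, a general complete intersection curve of high degree through them in this component is irreducible and avoids $\overline Y_s\setminus Y_s$. (If $d=1$, take the component itself.) Thus Theorem 3 applies at every point of $Y$, and $\Phi_X$ vanishes on the dense Zariski open subset $X^\circ$ of $X$. $\square$

*Remark* 1. The maps $f:\Sigma\to D^n$ and $g:\Sigma\to X$ given by Proposition 1 satisfy more than the definition requires. The source is a domain in $\mathbb C^n$, the two ramification divisors are equal, and both maps are unramified at the marked point. On the other hand, each use of Proposition 2 introduces a new large exponent $M$, and we have no bound on the degree of $f$. This is why the argument does not apply to $\Psi_X$.
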